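\documentclass[a4paper,11pt]{scrartcl}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\eps}{\varepsilon}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\title{Composition and splitting methods of quasi-polynomial length}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The classical composition and splitting methods of order $p$ have a number of
steps that is exponential in $p$, as is the number of their order conditions.
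This paper shows that $p^{O(\log p/\log\log p)}$ real steps suffice. The
construction substitutes the error terms of one method into another.
\end{abstract}

\noindent\textbf{Mathematics Subject Classification (2020):} 65L05, 65P10, 41A58, 81P68

\tableofcontents

\section{Introduction}

Composition is the standard way of raising the order of an integrator without
losing its geometric properties. Applied to a product of exponentials, it gives
the splitting methods, known in quantum computing as product formulas.

The classical constructions of order $p$ take exponentially many steps. The
number of order conditions is also exponential in $p$, which suggests that
nothing much better is possible.

We show that the exponential growth is not necessary. The main results are these:
\begin{itemize}
\item Theorem \ref{thm:main} gives real composition schemes of every order $p$
  for which the number of steps, and the sum of the absolute step sizes, are at most
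  \[ \exp\bigl(C(\log p)^2/\log\log p\bigr). \]
  The same coefficients work for every basic method.
\item Theorem \ref{thm:double} raises the order of any method from $q$ to $2q$
  in $8q+1$ steps. This is optimal up to a constant factor.
\item Corollary \ref{cor:ham} simulates a Hamiltonian by a single product
  formula, at a cost linear in the time up to a factor that is quasi-polynomial
  in the logarithm of time over precision.
\end{itemize}

Section \ref{sec:background} reviews earlier work and the algebraic language that we
borrow from the theory of aromatic B-series. Section \ref{sec:schemes} sets up
the notation, and Section \ref{sec:moments} solves a moment problem that is needed
twice. Section \ref{sec:double} shows how to double the order, and Section
\ref{sec:mult} how to multiply it by an arbitrary integer. Section
\ref{sec:final} contains the applications.

\section{Background}
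\label{sec:background}

Let $\varphi_h$ be a one-step method for an ordinary differential equation. A
\emph{composition method} has the form
\begin{equation}
  \varphi_{\gamma_s h}^{\eps_s}\circ\dots\circ\varphi_{\gamma_1 h}^{\eps_1},
  \qquad \gamma_i\in\RR,\quad \eps_i=\pm1 .
  \label{eq:comp}
\end{equation}
An inverse step is a step of the adjoint method, with the opposite step size. For a
symmetric method, $\varphi_h^{-1}=\varphi_{-h}$ and the signs $\eps_i$ can be
dropped. Surveys can be found in \cite{HLW06,BCM24}.

Methods of arbitrary order were obtained by Creutz and Gocksch \cite{CG89},
Suzuki \cite{Suz90} and Yoshida \cite{Yos90}. Starting from a symmetric method,
their recursions gain two orders at a time, and reach order $p$ in $3^{p/2-1}$
or $5^{p/2-1}$ steps.

Shorter methods are found by solving the order conditions
\cite{McL95,MS99} numerically. For $p=4,6,8,10$, symmetric compositions with
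$3,7,15,31$ steps are known \cite{HLW06,SS05}, and these are the numbers
predicted by counting parameters. See \cite{Mor22} for more recent searches, and
\cite{Bla01} for compositions whose basic method already has high order. Since
the conditions are indexed by a basis of a free Lie algebra, the same count
predicts exponential growth. We know of no earlier subexponential bound.

Polynomial bounds are known for two related problems. A \emph{linear
combination} of compositions reaches order $p$ in $O(p^2)$ steps, by
extrapolation \cite{BCR99,Chin10,LKW19}; see also \cite{BCS24}. Such a
combination is in general not symplectic, volume-preserving or unitary. Secondly,
free groups contain nontrivial words of polynomial length that agree with the
\emph{identity} to order $p$, see Elkasapy and Thom \cite{ET15}. We will use
extrapolation, but the resulting method is a pure composition.

\subsection{Composition and substitution}

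Our language of composition and substitution follows Bogfjellmo's treatment of aromatic B-series
\cite{Bog19}, which extends the theory for ordinary B-series in
\cite{CHV10,CEM11}.

There an integrator is an invertible element of a graded algebra, whose product
is composition. A second operation $b\star a$ replaces the vector field in the
series $a$ by the series $b$. The two operations are linked by
\begin{equation}
  b\star(a_1\cdot a_2)=(b\star a_1)\cdot(b\star a_2),\qquad
  b\star a^{-1}=(b\star a)^{-1},
  \label{eq:interact}
\end{equation}
see \cite[Section 6]{Bog19}. In \cite[Section 7]{Bog19}, an error term is
removed by substituting a suitably chosen vector field into a method of low order.

The classical recursions use \eqref{eq:interact} only to rescale the vector
field. We substitute vector fields that are made from the \emph{error} of the
current method. If these start in degree $r$, then an error of degree $m$ in the
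low-order method becomes an error of degree $mr$. The order is therefore
multiplied, where the classical recursions only add to it.

The argument needs nothing but the graded algebra and its substitutions. It
applies to aromatic B-series, but does not depend on the aromas.

\section{Composition schemes}
\label{sec:schemes}

Let $\A=\prod_{k\ge0}\A_k$ be a complete graded associative algebra over $\RR$,
with unit. Write $I_r=\prod_{k\geq r}\A_k$, so that $I_rI_{r'}\subseteq I_{r+r'}$.
The usual series define inverse bijections $\exp\colon I_1\to1+I_1$ and
$\log\colon 1+I_1\to I_1$. Both respect congruences modulo $I_r$.

For $\gamma\in\RR$, the \emph{dilation} $\delta_\gamma$ multiplies $\A_k$ by
$\gamma^k$. It is an algebra morphism.

\begin{definition}
A \emph{method} is an element $a\in1+I_1$. We write $L$ for its component of
degree one, and $a(\gamma)=\delta_\gamma a$. The method has \emph{order $p$} if
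\[ a\equiv\exp L \pmod{I_{p+1}}. \]
It is \emph{symmetric} if $a(-1)=a^{-1}$.
\end{definition}

Thus ``order $p$'' means order at least $p$, and every method has order one.

\begin{example}[Aromatic B-series]
Aromatic S-series with the composition product of \cite{Bog19} form such an
algebra, graded by the number of nodes. Here $\delta_\gamma$ is the substitution of
$\gamma f$ for the vector field $f$.
\end{example}

\begin{example}[One-step maps]
\label{exa:maps}
Let $\varphi_h$ be a smooth family of maps with $\varphi_0=\mathrm{id}$ and
$\partial_h\varphi_h|_{h=0}=f$. Expanding $g\mapsto g\circ\varphi_h$ in powers of
$h$ gives a series $a=\sum_k h^kD_k$ of differential operators, graded by the power
of $h$. The exact flow of $f$ gives $\exp L$, so order has its usual meaning. The
map \eqref{eq:comp} gives $a(\gamma_1)^{\eps_1}\cdots a(\gamma_s)^{\eps_s}$.
\end{example}

\begin{example}[Splitting]
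\label{exa:split}
Let $\F_N=\RR\langle\!\langle x_1,\dots,x_N\rangle\!\rangle$ be the algebra of
noncommutative power series, with $\deg x_j=1$. The Lie--Trotter method is
\[ \psi=e^{x_1}e^{x_2}\cdots e^{x_N},\qquad L=x_1+\dots+x_N . \]
\end{example}

\begin{definition}
A \emph{scheme} is a finite sequence $w=((\gamma_i,\eps_i))_{i=1}^s$ with
$\gamma_i\in\RR$ and $\eps_i=\pm1$. It acts on methods by
\[ w[a]=a(\gamma_1)^{\eps_1}\cdots a(\gamma_s)^{\eps_s}. \]
Its \emph{length} is $s$, its \emph{size} is $\sum_i|\gamma_i|$, and its
\emph{time} is $\sum_i\eps_i\gamma_i$.

A scheme \emph{raises order $q$ to $p$} if it has time $1$ and $w[a]$ has order $p$
for every method $a$ of order $q$, in every algebra $\A$. It \emph{has order $p$}
if it raises order $1$ to $p$.
\end{definition}

The component of degree one of $w[a]$ is $L$ multiplied by the time of $w$.

The next lemma contains the two forms of \eqref{eq:interact} that we need.

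\begin{lemma}
\label{lem:subst}
\begin{enumerate}[(a)]
\item For schemes $w,w'$ there is a scheme $w'\star w$ with
  $(w'\star w)[a]=w'[w[a]]$ for all $a$. Length, size and time are multiplicative
  under $\star$.
\item Let $r\ge1$ and $X_1,\dots,X_N\in I_r\subseteq\A$. The substitution
  $x_j\mapsto X_j$ is an algebra morphism $\F_N\to\A$ that commutes with $\exp$.
  It maps series without terms of degree less than $m$ into $I_{mr}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Since $\delta_{\gamma'}$ is a morphism,
$\delta_{\gamma'}(w[a])=\prod_i a(\gamma'\gamma_i)^{\eps_i}$. The inverse is
obtained by reversing the product and the signs. Replace each step of $w'$ by the
corresponding block.

(b) A monomial of degree $d$ is mapped into $I_{dr}$. Hence the substitution
converges on every series, and the claims follow.
\end{proof}

\section{Signed power sums}
\label{sec:moments}

A scheme cannot multiply an error term by an arbitrary real weight. It can only
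add or subtract dilated copies of it. The following lemma shows that few copies are
enough to imitate any weights. It is a variant of Markov's moment problem, and
the passage to an exponential in its proof is classical \cite{KN77}.

\begin{lemma}
\label{lem:moments}
Let $\rho>0$, and let $M_1,\dots,M_n$ be real numbers with $|M_k|\le\rho^k$. There
are real numbers $u_1,\dots,u_n,v_1,\dots,v_n$, of absolute value at most
$3n^2\rho$, such that
\[ \sum_{i=1}^n\bigl(u_i^k-v_i^k\bigr)=M_k,\qquad k=1,\dots,n. \]
\end{lemma}

\begin{proof}
After rescaling, we may assume that $\rho=1/(3n^2)$. Put
\[ F(x)=\exp\Bigl(-\sum_{k=1}^n\frac{M_k}{k}x^{-k}\Bigr)=\sum_{j\ge0}f_jx^{-j}. \]
This series is majorized by
$\exp\bigl(\sum_{k\geq1}\rho^kx^{-k}/k\bigr)=(1-\rho/x)^{-1}$, so
$|f_j|\le\rho^j$.

Let $Q$ be the Chebyshev polynomial of degree $n$, with roots
$v_1,\dots,v_n\in(-1,1)$. Let $Q_j$ be the polynomial part of $x^{-j}Q(x)$, and
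let $\|\cdot\|$ be the maximum norm on $[-1,1]$. Markov's inequality states that
$\|S'\|\le n^2\|S\|$ for every polynomial $S$ of degree at most $n$ \cite{Riv90}.
Since $Q_{j+1}(x)=(Q_j(x)-Q_j(0))/x$, the mean value theorem gives
\[ \|Q_{j+1}\|\le\|Q_j'\|\le n^2\|Q_j\|, \]
and therefore $\|Q_j\|\le n^{2j}$.

The polynomial part of $QF$ is $P=\sum_{j=0}^nf_jQ_j$. It has the same degree and
leading coefficient as $Q$, and
\[ \|P-Q\|\le\sum_{j\ge1}(\rho n^2)^j=\tfrac12 . \]
The polynomial $Q$ takes the values $\pm1$ alternately at $n+1$ points of $[-1,1]$.
Hence $P$ has $n$ real roots $u_1,\dots,u_n$ in $(-1,1)$.

From $P=QF+O(x^{-1})$ we get
\[ \prod_{i=1}^n\frac{1-u_i/x}{1-v_i/x}=\frac{P(x)}{Q(x)}=F(x)+O(x^{-n-1}). \]
Take logarithms and compare the coefficients of $x^{-1},\dots,x^{-n}$.
\end{proof}

\section{The doubling law}
\label{sec:double}

We begin with the simplest case, where only terms linear in the error have to be
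considered.

\begin{theorem}
\label{thm:double}
For every $q\ge1$ there is a scheme of length $8q+1$ that raises order $q$ to $2q$.
\end{theorem}

The idea is to go back and forth between the times $0$ and $1$, always in two
steps. The error of one such passage is a polynomial in the intermediate time, so
only $2q$ conditions have to be met.

\begin{proof}
Let $a$ have order $q$, and write
\[ a(t)=e^{tL}+R(t),\qquad R(t)=\sum_{k>q}t^kR_k,\quad R_k\in\A_k . \]
Put $g(t)=a(t)\,a(1-t)=e^L+G(t)$. Then $g(0)=a$, $G(t)\in I_{q+1}$, and
\[ G(t)\equiv R(t)\,e^{(1-t)L}+e^{tL}R(1-t)\pmod{I_{2q+2}}. \]
Thus, for $d\le2q$, the component of degree $d$ of $G(t)$ is a combination, with
coefficients in $\A_d$, of the polynomials
\begin{equation}
  t^k(1-t)^{d-k}\quad\text{and}\quad (1-t)^kt^{d-k},\qquad q<k\le d.
  \label{eq:polys}
\end{equation}

For a polynomial $S$ of degree at most $2q$, let
\[ \lambda(S)=\binom{2q}{q}^{-1}[t^q]\,\frac{S(t)}{(1-t)^{q+1}}, \]
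where $[t^q]$ denotes the coefficient of $t^q$. Then $\lambda(1)=1$. Clearly
$\lambda$ vanishes on multiples of $t^{q+1}$. It also vanishes on multiples of
$(1-t)^{q+1}$, because the quotient has degree less than $q$. Hence $\lambda$
annihilates all the polynomials \eqref{eq:polys}.

By Lemma \ref{lem:moments} with $n=2q$ and $M_k=\lambda(t^k)$, there are real
$u_i,v_i$ such that
\[ \lambda(S)=S(0)+\sum_{i=1}^{2q}\bigl(S(u_i)-S(v_i)\bigr)
   \qquad\text{whenever }\deg S\le 2q . \]
Define
\[ w[a]=a\cdot\prod_{i=1}^{2q}g(v_i)^{-1}g(u_i). \]
This scheme has length $8q+1$ and time $1$. Modulo $I_{2q+2}$,
\[ g(v)^{-1}g(u)=1+g(v)^{-1}\bigl(G(u)-G(v)\bigr)
   \equiv1+e^{-L}\bigl(G(u)-G(v)\bigr), \]
and consequently
\[ w[a]\equiv e^L+G(0)+\sum_{i=1}^{2q}\bigl(G(u_i)-G(v_i)\bigr). \]
In each degree $d\le2q$, the terms after $e^L$ are the result of applying
$\lambda$ to the component of degree $d$ of $G$. They therefore vanish.
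\end{proof}

By Lemma \ref{lem:subst}(a), repeated doubling gives order $p=2^k$ with length
\[ \prod_{j=0}^{k-1}(2^{j+3}+1)\le2\cdot2^{(k^2+5k)/2}, \]
which is already subexponential. Some values are listed in Appendix
\ref{app:table}.

The length in Theorem \ref{thm:double} cannot be reduced by more than a constant
factor.

\begin{proposition}
\label{prop:lower}
A scheme that raises order $q$ to $p>q$ has length at least $p-q+1$.
\end{proposition}

\begin{proof}
Take $a=\exp(L+Y_{q+1}+\dots+Y_p)$ in the commutative power series algebra with
generators $L$ of degree $1$ and $Y_k$ of degree $k$. Then $w[a]$ has order $p$
only if $\sum_i\eps_i\gamma_i^k=0$ for $q<k\le p$.

Suppose that the $\gamma_i$ take at most $p-q$ distinct nonzero values. By
Vandermonde's determinant, the signs attached to each of these values add up to
zero. The time of $w$ is then $0$, a contradiction.
\end{proof}

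\section{The multiplication law}
\label{sec:mult}

Doubling the order $\log_2m$ times multiplies it by $m$, at the price of a
polynomial factor in each round. We now show that one polynomial factor is enough.

We will substitute error terms into an auxiliary scheme. The exponentials of
these terms are available only to integer powers, so the auxiliary scheme must
have integer steps.

\begin{lemma}
\label{lem:integer}
For every $m\ge2$ there is a scheme $z_m$ with positive integer steps $\gamma_i$,
time $K\ge1$ and size at most $2^{m^2/2}$, such that
\[ z_m[a]\equiv\exp(KL)\pmod{I_m}\qquad\text{for every method }a. \]
\end{lemma}

\begin{proof}
This is the classical recursion, with integer coefficients. Let $z_2[a]=a$. Suppose
that $b=z_j[a]\equiv e^{KL}+R$ modulo $I_{j+1}$, with $R\in\A_j$. Since $RI_1$ and
$I_1R$ lie in $I_{j+1}$,
\[ b^{2^j}\equiv e^{2^jKL}+2^jR,\qquad b(2)^{-1}\equiv e^{-2KL}-2^jR
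   \pmod{I_{j+1}}. \]
Hence $z_{j+1}[a]=b^{2^j}\,b(2)^{-1}$ is congruent to $\exp((2^j-2)KL)$ modulo
$I_{j+1}$. The size of $z_m$ is
\[ \prod_{j=2}^{m-1}(2^j+2)\le e\cdot2^{m(m-1)/2-1}\le2^{m^2/2}. \qedhere \]
\end{proof}

\begin{theorem}
\label{thm:mult}
Let $r,m\ge2$ and $p=mr-1$. There is a scheme that raises order $r-1$ to $p$, with
\[ \text{length}\le2^{m^2/2+1}p^3,\qquad
   \text{size}\le12\cdot6^m\,2^{m^2/2}p^4 . \]
\end{theorem}

The correction that $a$ needs is $a^{-1}e^L$. The proof first writes its logarithm
as a linear combination of logarithms of short compositions, by extrapolation.
Lemma \ref{lem:moments} then turns all the weights into $\pm K$. What remains is to
exponentiate a sum of small terms, and this is done by substituting them into
$z_m$.

\begin{proof}
Let $a$ have order $r-1$, so that $\log a=L+\sum_{k\ge r}Y_k$ with $Y_k\in\A_k$.
Let $K$ be the time of $z_m$.

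(1) \emph{Extrapolation.} For $x\in\RR$, put
\[ g_x=\exp\Bigl(L+\sum_{k\ge r}x^{k-1}Y_k\Bigr),\qquad
   U(x)=\log\bigl(a^{-1}g_x\bigr). \]
Then $g_0=e^L$, and $g_{1/n}=a(1/n)^n$ for every positive integer $n$. In
particular $U(1)=0$. Since $g_x\equiv a$ modulo $I_r$, we have $U(x)\in I_r$.

The series $U(x)$ is made from $L$ and the $Y_k$, and each occurrence of $Y_k$
carries a factor $1$ or $x^{k-1}$. Its component of degree $d$ is therefore a
polynomial in $x$ of degree at most $d-1$. Lagrange interpolation at
$1,\frac12,\dots,\frac1p$ gives
\begin{equation}
  U(0)\equiv\sum_{n=2}^pc_n\,U(1/n)\pmod{I_{p+1}},\qquad
  c_n=\prod_{\substack{1\le j\le p\\ j\ne n}}\frac{n}{n-j}.
  \label{eq:extrap}
\end{equation}
The weights satisfy
\[ |c_n|=\binom{p-1}{n-1}\frac{n^{p-1}}{(p-1)!}
   \le2^{p-1}\frac{p^p}{p!}\le6^p . \]

(2) \emph{Removing the weights.} Fix $n\in\{2,\dots,p\}$. Let $M_k=0$ for
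$1\le k<r$, and $M_k=c_n/K$ for $r\le k\le p$. Since $p<mr$, we have
$|M_k|\le(6^m)^k$. Lemma \ref{lem:moments} gives real numbers $u_{ni},v_{ni}$,
$i=1,\dots,p$, with these signed power sums and of absolute value at most
$3p^26^m$. As $U(1/n)\in I_r$, it follows that
\begin{equation}
  \sum_{i=1}^p\bigl(\delta_{u_{ni}}-\delta_{v_{ni}}\bigr)U(1/n)
  \equiv\frac{c_n}{K}\,U(1/n)\pmod{I_{p+1}}.
  \label{eq:weights}
\end{equation}
List the $N=2p(p-1)$ elements $\delta_{u_{ni}}U(1/n)$ and $-\delta_{v_{ni}}U(1/n)$
as $X_1,\dots,X_N$. They lie in $I_r$. By \eqref{eq:extrap} and \eqref{eq:weights},
\begin{equation}
  K(X_1+\dots+X_N)\equiv U(0)\pmod{I_{p+1}}.
  \label{eq:sum}
\end{equation}
Because dilations are algebra morphisms,
\[ \exp\bigl(\delta_uU(1/n)\bigr)=a(u)^{-1}a(u/n)^n . \]
Thus each $e^{\pm X_j}$ is obtained from $a$ by a scheme of time $0$, length at most
$p+1$ and size at most $6p^26^m$. These schemes do not depend on $a$ or $\A$.

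(3) \emph{Substitution.} Apply $z_m$ to the Lie--Trotter method $\psi\in\F_N$. By
Lemma \ref{lem:integer},
\[ z_m[\psi]-\exp\bigl(K(x_1+\dots+x_N)\bigr) \]
has no terms of degree less than $m$. Substitute $X_j$ for $x_j$, and let
$b\in\A$ be the image of $z_m[\psi]$. Since $mr=p+1$, Lemma \ref{lem:subst}(b) and
\eqref{eq:sum} give
\[ b\equiv\exp\bigl(K(X_1+\dots+X_N)\bigr)\equiv\exp U(0)=a^{-1}e^L
   \pmod{I_{p+1}}. \]
Hence $ab\equiv e^L$ modulo $I_{p+1}$.

(4) \emph{Counting.} For a positive integer $\gamma$, the image of $\psi(\gamma)$ is
$(e^{X_1})^\gamma\cdots(e^{X_N})^\gamma$. Therefore $b$ is a product of at most
$2^{m^2/2}N$ factors $e^{\pm X_j}$. By (2), we have $ab=w[a]$ for a scheme $w$ of
time $1$ that is independent of $a$. Its length is at most
\[ 1+2^{m^2/2}\cdot2p(p-1)(p+1)\le2^{m^2/2+1}p^3, \]
and its size is at most
\[ 1+2^{m^2/2}\cdot2p(p-1)\cdot6p^26^m\le12\cdot6^m\,2^{m^2/2}p^4 . \qedhere \]
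\end{proof}

The main theorem follows by letting $m$ grow slowly with the order.

\begin{theorem}
\label{thm:main}
There is an absolute constant $C$ such that, for every $p\ge16$, there is a scheme
of order $p$ whose length and size are both at most
\[ B(p)=\exp\Bigl(C\,\frac{(\log p)^2}{\log\log p}\Bigr). \]
\end{theorem}

\begin{proof}
Put $\ell=\log_2p\ge4$ and $m=\lfloor\sqrt\ell\rfloor\ge2$. Then
$m^4\ge(m+1)^2>\ell$. Let $J$ be the least integer with $2m^J>p$. Then
$m^{J-1}\le p$, so
\[ J\le1+\frac{4\ell}{\log_2\ell}. \]

For $j=1,\dots,J$, Theorem \ref{thm:mult} with $r=2m^{j-1}$ gives a scheme $w_j$
that raises order $2m^{j-1}-1$ to $2m^j-1$. By Lemma \ref{lem:subst}(a), the scheme
$w_J\star\dots\star w_1$ has order $2m^J-1\ge p$.

We have $2m^j\le mp\le p^2$, $2^{m^2/2}\le p^{1/2}$ and $6^m\le6^{\ell/2}\le p^{1.3}$.
Hence each $w_j$ has length and size at most $p^{11}$. The length and size of the
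product are at most $p^{11J}$.
\end{proof}

All the coefficients are obtained from Chebyshev nodes and the roots of explicit
polynomials with rational coefficients. No multivariate system has to be solved.

\begin{remark}
A better choice of $z_m$ can only improve the constant $C$. Let $j<m$ be a prime,
and let $N\geq j$. The coefficient of $x_1x_2\cdots x_j$ in a product of factors
$e^{\pm x_i}$ is an integer. In $\exp(K\sum_i x_i)$ it is $K^j/j!$. So every prime
below $m$ divides $K$, and the size of $z_m$ is at least exponential in $m$.

Proposition \ref{prop:lower} gives the lower bound $p$ for the length of a scheme of
order $p$. We do not know whether a polynomial length can be reached.
\end{remark}

\section{Splitting methods and Hamiltonian simulation}
\label{sec:final}

Since the schemes are universal, Theorem \ref{thm:main} applies to each of the
examples in Section \ref{sec:schemes}.

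\begin{corollary}
\label{cor:ode}
Let $p\geq16$.
\begin{enumerate}[(a)]
\item For a sum of $N$ vector fields or operators, there is a real splitting
  method of order $p$ with at most $N B(p)$ exponentials.
\item There is a palindromic sequence $\gamma_1,\dots,\gamma_s$, with $s\le2B(p)$
  and $\sum_i\gamma_i=1$, such that $a(\gamma_1)\cdots a(\gamma_s)$ is symmetric
  and has order $p$ for every symmetric method $a$.
\item There is a symmetric, symplectic, diagonally implicit Runge--Kutta method of
  order $p$ with at most $2B(p)$ stages.
\end{enumerate}
\end{corollary}

\begin{proof}
Let $w$ be the scheme of Theorem \ref{thm:main}.

(a) Apply $w$ to the Lie--Trotter method.

(b) For symmetric $a$, the method $b=w[a]=\prod_ia(\eps_i\gamma_i)$ has order $p$.
So does $b^*=b(-1)^{-1}$, which is the same product in reverse order. The method
$b(\frac12)\,b^*(\frac12)$ is palindromic, symmetric and of order $p$.

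(c) Apply (b) to the implicit midpoint rule. The composition is the Runge--Kutta
method with weights $\gamma_i$ and coefficients $a_{ii}=\gamma_i/2$,
$a_{ij}=\gamma_j$ for $j<i$, and $a_{ij}=0$ for $j>i$.
\end{proof}

Any property that is preserved under composition and inversion passes from the
basic method to these methods. For instance, the volume-preserving integrators of
\cite{FS95} can be raised to order $p$ in $B(p)$ steps.

Our last application uses the bound on the size. Let $H=H_1+\dots+H_N$ be a sum of
Hermitian matrices, and put $\tau=t\sum_j\|H_j\|$. The task is to approximate
$e^{-itH}$, within $\eta$ in operator norm, by a product of exponentials of
the individual terms.

By optimizing the order of Suzuki's formulas, Berry, Ahokas, Cleve and Sanders
\cite{BACS07} obtained a cost in which $\tau$ is multiplied by
$\exp\bigl(O(\sqrt{\log(\tau/\eta)})\bigr)$, for fixed $N$. Sharper error
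estimates in terms of commutators are given in \cite{CSTWZ21}, for the same
formulas. A logarithmic dependence on $1/\eta$ is possible with auxiliary qubits
and controlled operations \cite{LC17}. The following bound uses neither.

\begin{corollary}
\label{cor:ham}
Let $\tau\ge1$ and $0<\eta\leq2^{-16}$, and put $\kappa=\log_2(\tau/\eta)$. There is a
product of at most
\[ N\tau\,\exp\Bigl(C'\,\frac{(\log\kappa)^2}{\log\log\kappa}\Bigr) \]
factors $e^{-i\theta H_j}$, with $\theta\in\RR$, that is within $\eta$ of
$e^{-itH}$. The constant $C'$ is absolute.
\end{corollary}

\begin{proof}
Let $w$ be the scheme of order $p$ from Theorem \ref{thm:main}, with length $s$ and
size $\Lambda$. Since $w$ has time $1$, we have $\Lambda\ge1$. Put
$\alpha=\sum_j\|H_j\|$, and let $W(h)$ be obtained from $w[\psi]$ by substituting
$-ihH_j$ for $x_j$.

For real $h$, every factor of $W(h)$ is unitary. Leibniz' rule therefore gives
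$\|W^{(p+1)}(h)\|\le(\Lambda\alpha)^{p+1}$, and the same bound holds for $e^{-ihH}$.
The Taylor coefficients of the two functions agree up to degree $p$, so
\[ \|W(h)-e^{-ihH}\|\le\frac{2(\Lambda\alpha h)^{p+1}}{(p+1)!},\qquad h\geq0. \]
Take $n=\lceil\Lambda\tau\rceil\le2\Lambda\tau$ steps of size $h=t/n$. By unitarity
the errors add, and
\[ \|W(h)^n-e^{-itH}\|\le\frac{4B(p)\,\tau}{(p+1)!}. \]
There is an absolute constant $p_0\geq16$ such that $4B(p)/(p+1)!\le2^{-p}$ for
$p\ge p_0$. With $p=\max(p_0,\lceil\kappa\rceil)$ the error is at most $\eta$. The
number of factors is $Nsn\le2N\tau B(p)^2$.
\end{proof}

These results concern the growth with the order. Our schemes contain long
steps of both signs, and we do not claim that they compete with optimized methods
at the orders used in practice.

\appendix
\section{Table for the doubling law}
\label{app:table}

Table \ref{tab:steps} counts the steps of a symmetric basic method. The last column
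starts from the triple jump method of order $8$ and applies Theorem
\ref{thm:double} repeatedly.

\begin{table}[h!]
\centering
\begin{tabular}{r|r|r}
order $p$ & triple jump, $3^{p/2-1}$ & doubling law\\
\hline
$8$   & $27$                      & $27$\\
$16$  & $2\,187$                  & $1\,755$\\
$32$  & $14\,348\,907$            & $226\,395$\\
$64$  & $\approx6.2\cdot10^{14}$  & $58\,183\,515$\\
$128$ & $\approx1.1\cdot10^{30}$  & $\approx3.0\cdot10^{10}$
\end{tabular}
\caption{Number of steps}
\label{tab:steps}
\end{table}

\end{document}
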